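\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textup{(\arabic*)},nosep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
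\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Nuc}{\mathrm{Nuc}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\Prd}{\mathrm{Pr}^{\mathrm{dbl}}_{\mathrm{st}}}
\newcommand{\iso}{\xrightarrow{\simeq}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\colim}{colim}

\title{Chromatic Purity at the Morava $K$-Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for $n\geq2$, the $K(n)$-local continuous $K$-theory of a dualizable stable category depends only on its $K(n)\oplus K(n-1)$-localization, and that no smaller Bousfield class has this property. For ring spectra this answers a question of Land--Mathew--Meier--Tamme. We deduce it from a purity theorem with coefficients in an arbitrary $\bE_\infty$-ring, which holds for every finitary localizing invariant and has telescopic purity as the case of the sphere.

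The same method shows that $K(n+1)$-local $K$-theory satisfies descent along $L_{K(n)}\bS\to E_n$, and hence hyperdescent for the full Morava stabilizer group. The corresponding descent map in $T(n+1)$-local $K$-theory turns out to be exactly $K(n+1)$-localization.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The purity theorem says how much of a ring spectrum is visible to its algebraic $K$-theory at one chromatic height. It was proved by Land--Mathew--Meier--Tamme \cite{LMMT24} and Clausen--Mathew--Naumann--Noel \cite{CMNN24}. Jin \cite{Jin26} extended it to Efimov's continuous $K$-theory \cite{Efi24} and gave a version in terms of nuclear completion. Write $M_n^{2,f}\C:=\fib(L_n^f\C\to L_{n-2}^f\C)$.

\begin{theorem*}[Telescopic purity, {\cite{LMMT24,CMNN24}, \cite[\S3.1]{Jin26}}]
Let $n\geq1$. Every $T(n)\oplus T(n-1)$-equivalence of $\bE_1$-rings induces an equivalence on $K_{T(n)}$. For every dualizable stable category $\C$ there are canonical equivalences
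\[
K^{\cont}_{T(n)}(\C)\iso K^{\cont}_{T(n)}(L_n^f\C)\xleftarrow{\simeq}K^{\cont}_{T(n)}(M_n^{2,f}\C).
\]
\end{theorem*}

Telescopic localizations are much less accessible than localizations at the Morava $K$-theories. Land--Mathew--Meier--Tamme asked whether $K(R)\to K(L_{K(n)\oplus K(n-1)}R)$ is a $K(n)$-local equivalence for $n\geq2$ \cite{LMMT24}. The telescope conjecture would have implied this, but Burklund--Hahn--Levy--Schlank \cite{BHLS23} showed that it fails at every height $n\geq2$. So the kernel of $L_n^f\Sp\to L_n\Sp$ is a nonzero dualizable category, and one has to control its contribution to $K$-theory.

A related problem concerns descent. Ausoni--Rognes \cite{AR08} conjectured that $T(n+1)$-local $K$-theory satisfies descent for $K(n)$-local Galois extensions. For finite $p$-groups this is proved in \cite{CMNN24}. The case of the profinite extension $L_{K(n)}\bS\to E_n$ is raised in \cite[Example 4.17]{CMNN24} and \cite[\S1.1]{BMCSY25}. Profinite descent fails $T(n+1)$-locally by \cite{BHLS23}, while Ben-Moshe--Carmeli--Schlank--Yanovski \cite{BMCSY25} proved it $K(n+1)$-locally for the cyclotomic subextension.

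We settle both problems using one observation. For an $\bE_\infty$-ring $A$, the map $A\to A\otimes\THH(A)$ has an $S^1$-equivariant retraction. This retraction need not respect the Frobenius. However, $\TC$ is the fiber of a map between two functors that see only the circle action, so the retraction still forces descent along $\bS\to A$ to be nilpotent, of exponent at most $2$, after tensoring with $A$.

\subsection*{Main results}
\addcontentsline{toc}{subsection}{Main results}

For a dualizable stable category $\C$, put
\[
M_n^2\C:=\fib(L_n\C\to L_{n-2}\C),\qquad
\Nuc_{K(n)\oplus K(n-1)}(\C):=\underline{\mathrm{Hom}}^{\mathrm{dbl}}_{L_n\Sp}(M_n^2\Sp,L_n\C),
\]
where the internal Hom is taken in dualizable $L_n\Sp$-modules. The first category is equivalent to $L_{K(n)\oplus K(n-1)}\C$, and the second is the completion of $L_n\C$ along $M_n^2\Sp$; see \cite[\S1.3, \S2.3]{Jin26}.

\begin{maintheorem}[Morava purity, Theorem \ref{thm:morava}]\label{A}
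Let $n\geq2$. For every $\bE_1$-ring $R$, the localization map induces an equivalence
\[
K_{K(n)}(R)\iso K_{K(n)}(L_{K(n)\oplus K(n-1)}R).
\]
For every dualizable stable category $\C$, the functors
\[
\C\to L_n\C\leftarrow M_n^2\C\qquad\text{and}\qquad\C\to\Nuc_{K(n)\oplus K(n-1)}(\C)
\]
induce equivalences on $K^{\cont}_{K(n)}$.
\end{maintheorem}

At height $1$ there is nothing new to prove, since $L_1^f=L_1$. Theorem \ref{A} and telescopic purity are the cases $A=\MU$ and $A=\bS$ of a single statement.

\begin{maintheorem}[Purity with coefficients, Theorem \ref{thm:coeff}]\label{B}
Let $n\geq2$, let $A$ be an $\bE_\infty$-ring, and let $F:\Prd\to\Sp$ be a finitary localizing invariant. If a map $\C\to\D$ in $\Prd$ becomes an equivalence after tensoring with $M_n^{2,f}\Mod(A)$, then $F(\C)\to F(\D)$ is an $A\otimes T(n)$-equivalence. Likewise, $F$ sends $A\otimes(T(n)\oplus T(n-1))$-equivalences of $\bE_1$-rings to $A\otimes T(n)$-equivalences.
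\end{maintheorem}

The Bousfield class in Theorem \ref{A} cannot be lowered.

\begin{maintheorem}[Optimality, Theorem \ref{thm:optimal}]\label{Copt}
Let $n\geq2$ and let $E$ be a spectrum. Then $K_{K(n)}$ inverts all $E$-equivalences of $\bE_1$-rings if and only if $\langle E\rangle\geq\langle K(n)\oplus K(n-1)\rangle$.
\end{maintheorem}

For $K_{T(n)}$ we show that $\langle E\rangle\geq\langle T(n)\oplus K(n-1)\rangle$ is necessary. In particular, Theorem \ref{A} becomes false if $K_{K(n)}$ is replaced by $K_{T(n)}$. We do not know whether this necessary condition is sufficient when $n\geq3$; see Question \ref{q}.

We now turn to descent. Let $E_n$ be the Lubin--Tate theory of the Honda formal group over $\bF_{p^n}$, and let $\bG_n$ be the extended Morava stabilizer group.

\begin{maintheorem}[Lubin--Tate descent, Theorem \ref{thm:descent}]\label{Ddesc}
Let $n\geq1$, and let $\C$ be an $L_n^f$-local dualizable stable category. Then
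\[
K^{\cont}_{K(n+1)}(\C)\iso\Tot K^{\cont}_{K(n+1)}\bigl(\Mod(E_n^{\otimes\bullet+1})\otimes\C\bigr).
\]
Moreover, the map
\[
K^{\cont}_{T(n+1)}(\C)\to\Tot K^{\cont}_{T(n+1)}\bigl(\Mod(E_n^{\otimes\bullet+1})\otimes\C\bigr)
\]
exhibits its target as the $K(n+1)$-localization of its source.
\end{maintheorem}

Thus telescopic descent holds for $\C$ precisely when $K^{\cont}(\C)$ satisfies the telescope conjecture at height $n+1$.

\begin{corollary*}[Hyperdescent, Corollary \ref{cor:hyper}]
Let $n\geq1$. The assignment $\bG_n/U\mapsto K_{K(n+1)}(E_n^{hU})$ is a hypersheaf on finite continuous $\bG_n$-sets, and
\[
K_{K(n+1)}(L_{K(n)}\bS)\simeq K_{K(n+1)}(E_n)^{h\bG_n},
\]
where the right side denotes continuous homotopy fixed points.
\end{corollary*}

\subsection*{Relation to other work}
\addcontentsline{toc}{subsection}{Relation to other work}

Telescopic purity is an input to our arguments. Its proof in \cite{LMMT24} passes through the homology of infinite loop spaces. Kuhn's results on their Morava $K$-theory \cite{Kuh06} require telescopic hypotheses at lower heights, and we do not take that route. The nuclear statement in Theorem \ref{A} is modeled on the one in \cite{Jin26}. The passage from $K$-theory to all finitary localizing invariants is a formal consequence of theorems of Efimov \cite{Efi25} and Ramzi--Sosnilo--Winges \cite{RSW25}.

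Descent along $\bS\to\MU$ for $K$-theory and $\TC$ of connective rings is due to Dundas--Rognes \cite{DR18}. It rests on connectivity estimates, which do not survive chromatic localization. Our Theorem \ref{thm:key} provides a uniform nilpotence bound, which does. The language of nilpotence is adapted from \cite{Mat16,MNN17}. Proposition \ref{prop:etale} is a variant of the \'etale nilpotence results for $\TC$ of Clausen--Mathew \cite{CM21}, and its proof uses their method.

For $n=1$ the extension $L_{K(1)}\bS\to E_1$ is the cyclotomic one, so that case of the hyperdescent statement is in \cite{BMCSY25}. The second half of Theorem \ref{Ddesc} uses Angelini-Knoll's proof of the telescope conjecture for $K(\BP\langle n\rangle)$ \cite{AK26}, which we transfer to $E_n$ as in Ben-Moshe's paper \cite{BM26}. Burklund--Clausen have announced Galois descent for all finite groups (see \cite[\S3.2]{Jin26}), and Burklund--Clausen--Levy have unpublished work on the Galois theory of the $T(n)$-local sphere (see \cite{BM26}). We use neither.

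\subsection*{Outline}
\addcontentsline{toc}{subsection}{Outline}

Section \ref{sec:1} sets up nilpotence for localizing invariants. Section \ref{sec:2} proves two nilpotence results by trace methods. Section \ref{sec:3} deduces purity, its optimality, and descent. The \'etale material of Section \ref{sec:2.2} is needed only for descent.

\subsection*{Notation and conventions}
\addcontentsline{toc}{subsection}{Notation and conventions}

\begin{enumerate}
\item Categories are $\infty$-categories, and $\Prd$ is the category of dualizable stable categories and strongly continuous functors.
\item A prime $p$ is fixed. As in \cite{Jin26}, $T(0)=\bS[1/p]$, $L_n^f=L_{T(0)\oplus\cdots\oplus T(n)}$ and $L_n=L_{T(0)\oplus K(1)\oplus\cdots\oplus K(n)}$. Both localizations are smashing, and they act on categories by tensoring with $L_n^f\Sp$ and $L_n\Sp$.
\item We write $K_W=L_WK$. The relation $\langle E\rangle\geq\langle W\rangle$ means that $E$-acyclic spectra are $W$-acyclic.
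\item For $n\geq1$ and $V$ finite $p$-local of type $n$, we use the standard facts $L_n^fV\simeq T(n)$, $\langle L_nV\rangle=\langle K(n)\rangle$, $L_{T(n)}=L_VL_n^f$ and $L_{K(n)}=L_VL_n$; see \cite{HS99}. We also use that $L_n^f\MU\simeq L_n\MU$ for all $n\geq0$ \cite{Rav93,Hov95}. It implies
\begin{equation}\label{eq:MU}
\langle\MU\otimes T(n)\rangle=\langle K(n)\rangle\qquad(n\geq1).
\end{equation}
\end{enumerate}

\section{Nilpotence of localizing invariants}\label{sec:1}

This section is formal. We recall two facts about motives and then introduce the notion of nilpotence used in all our proofs.

\subsection{Motives}

Let $\Prd\to\Mot$, $\C\mapsto[\C]$, be the universal finitary localizing invariant \cite{BGT13,Efi24}. It is symmetric monoidal. For an $\bE_1$-ring $R$ we write $[R]:=[\Mod(R)]$. An \emph{invariant} will mean a finitary localizing invariant $\Prd\to\Sp$, or equivalently a colimit preserving functor $\Mot\to\Sp$. Viewed in this way, continuous $K$-theory is written $K$. If $F$ is an invariant, so are $W\otimes F$ and $F(Y\otimes-)$ for any spectrum $W$ and any motive $Y$. We use the following results.
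\begin{enumerate}[label=(M\arabic*)]
\item Every motive is the motive of a compactly generated category \cite[Theorem 1.5]{RSW25}. By the Schwede--Shipley theorem, every motive is therefore a filtered colimit of motives $[R]$.
\item Every invariant has the form $K(Y\otimes-)$ for a motive $Y$ \cite[Introduction]{Efi25}.
\end{enumerate}

\begin{definition}
Let $W$ be a spectrum. A map $f$ of motives is a \emph{motivic $W$-equivalence} if $W\otimes F(f)$ is an equivalence for every invariant $F$.
\end{definition}

Such maps are stable under tensoring with any motive.

\begin{lemma}\label{lem:motivic}
\leavevmode
\begin{enumerate}
\item Let $E,W$ be spectra such that $W\otimes K$ inverts all $E$-equivalences of $\bE_1$-rings. Then every $E$-equivalence of $\bE_1$-rings induces a motivic $W$-equivalence.
\item Let $n\geq1$. A $T(n)\oplus T(n-1)$-equivalence of $\bE_1$-rings induces a motivic $T(n)$-equivalence. So does a map $f$ in $\Prd$ for which $M_n^{2,f}f$ is an equivalence.
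\end{enumerate}
\end{lemma}
\begin{proof}
By (M2) and (M1), it is enough to test on the invariants $K([R]\otimes-)$. Tensoring with $R$ preserves $E$-equivalences, which proves (1). Tensoring with $\Mod(R)$ commutes with $M_n^{2,f}$, so (2) follows in the same way from telescopic purity.
\end{proof}

Bounded above spectra are $T(i)$-acyclic for $i\geq1$. Hence, for $n\geq2$ and every $\bE_1$-ring $R$,
\begin{equation}\label{eq:cover}
[\tau_{\geq0}R]\to[R]\quad\text{is a motivic $T(n)$-equivalence.}
\end{equation}

\subsection{Nilpotent invariants}

For an $\bE_\infty$-ring $A$, let $J_A:=\fib(\one\to[A])\in\Mot$. By \cite[Proposition 2.14]{MNN17} there is a tower of fiber sequences
\begin{equation}\label{eq:tot}
J_A^{\otimes m}\to\one\to\Tot_{m-1}[A^{\otimes\bullet+1}].
\end{equation}

\begin{definition}
An invariant $F$ is \emph{$A$-nilpotent of exponent at most $m$} if, for every motive $X$, the map $F(J_A^{\otimes m}\otimes X)\to F(X)$ is zero on homotopy groups. It is \emph{$A$-nilpotent} if this holds for some $m$.
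\end{definition}

By (M1), it suffices to check the condition, with a fixed $m$, for the motives $X=[R]$.

\begin{lemma}\label{lem:nil}
Let $A,B$ be $\bE_\infty$-rings and let $F$ be an invariant.
\begin{enumerate}
\item If $F$ is $A$-nilpotent of exponent at most $m$, so are $F(Y\otimes-)$ and $W\otimes F$ for every motive $Y$ and spectrum $W$.
\item The $A$-nilpotent invariants are closed under retracts and extensions.
\item If there is a map of $\bE_\infty$-rings $A\to B$, then $F([B]\otimes-)$ is $A$-nilpotent.
\item If $F$ is $B$-nilpotent and $F([B]\otimes-)$ is $A$-nilpotent, then $F$ is $A$-nilpotent.
\item If $F$ is $A$-nilpotent, then $F(X)\iso\Tot F([A^{\otimes\bullet+1}]\otimes X)$ for every motive $X$. The associated spectral sequence has a horizontal vanishing line at a finite page.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Replace $X$ by $Y\otimes X$ or $W\otimes X$, and use $W\otimes F(X)\simeq F(W\otimes X)$.

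(2) Retracts are clear. Let $F'\to F\to F''$ be a fiber sequence whose outer terms have exponents at most $m'$ and $m''$. Take a class in $\pi_*F(J_A^{\otimes(m'+m'')}\otimes X)$. Its image in $\pi_*F(J_A^{\otimes m'}\otimes X)$ vanishes in $F''$, so it lifts to $F'$, and hence it vanishes in $\pi_*F(X)$.

(3) The map $[B]\to[A]\otimes[B]$ has a retraction, so $J_A\otimes[B]\to[B]$ is null.

(4) Suppose $F$ is $B$-nilpotent of exponent at most $m$, and put $Q:=\cof(J_B^{\otimes m}\to\one)$. Then $Q$ has a finite filtration with quotients $[B]\otimes J_B^{\otimes i}$. So $F(Q\otimes-)$ is $A$-nilpotent by (1) and (2). The natural map $\pi_*F(X)\to\pi_*F(Q\otimes X)$ is injective for all $X$, so $F$ is $A$-nilpotent as well.

(5) In the tower $(F(J_A^{\otimes k}\otimes X))_k$, every composite of $m$ consecutive maps is zero on homotopy groups, for some fixed $m$. Both assertions follow from this and \eqref{eq:tot}.
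\end{proof}

\section{Nilpotence through the cyclotomic trace}\label{sec:2}

Throughout this section $n\geq2$, and $V$ is a finite $p$-local spectrum of type $n$ with a $v_n$-self map $v$, so that $T(n)=V[v^{-1}]$. We use three facts about topological cyclic homology.
\begin{enumerate}[label=(T\arabic*)]
\item For a connective $\bE_1$-ring $R$, the trace $K(R)\to\TC(R)$ is a $T(n)$-equivalence \cite[Corollary 4.30]{LMMT24}.
\item $\THH$ is a symmetric monoidal functor from $\bE_1$-rings to cyclotomic spectra. For a bounded below cyclotomic spectrum $Y$ there is a natural fiber sequence
\[
V\otimes\TC(Y)\to V\otimes Y^{hS^1}\to V\otimes Y^{tS^1}.
\]
See \cite[\S IV.2, Corollary II.4.3]{NS18}.
\item $\TC/p$ preserves colimits of connective cyclotomic spectra \cite[Theorem 2.7]{CMM21}.
\end{enumerate}
Since $V$ lies in the thick subcategory generated by $\bS/p$, (T3) also holds for $V\otimes\TC$. So for a connective spectrum $W$ and a bounded below cyclotomic spectrum $Y$, the assembly map is an equivalence
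\begin{equation}\label{eq:assembly}
W\otimes V\otimes\TC(Y)\iso V\otimes\TC(W\otimes Y).
\end{equation}
On the right side, the circle acts trivially on $W$.

\subsection{Nilpotence with coefficients}

\begin{lemma}\label{lem:square}
Let $Y_2\to Y_1\to Y_0$ be maps of bounded below cyclotomic spectra, each of which is null in $\Sp^{BS^1}$. Then the composite induces zero on $\pi_*(V\otimes\TC(-))$.
\end{lemma}
\begin{proof}
Both maps induce null maps on $(-)^{hS^1}$ and on $(-)^{tS^1}$. Let $x\in\pi_k(V\otimes\TC(Y_2))$, with images $x_1$ and $x_0$. Then $x_1$ vanishes in $\pi_k(V\otimes Y_1^{hS^1})$. By (T2), $x_1=\partial y$ for some $y\in\pi_{k+1}(V\otimes Y_1^{tS^1})$. The image of $y$ in $\pi_{k+1}(V\otimes Y_0^{tS^1})$ is zero, so $x_0=0$ by naturality of $\partial$.
\end{proof}

\begin{theorem}\label{thm:key}
Let $A$ be an $\bE_\infty$-ring and $F$ an invariant. Then $A\otimes T(n)\otimes F$ is $A$-nilpotent of exponent at most $2$.
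\end{theorem}
\begin{proof}
By (M2) and Lemma \ref{lem:nil}(1), we may take $F=K$. We have to show that
\begin{equation}\label{eq:goal}
A\otimes T(n)\otimes K(J_A^{\otimes2}\otimes[R])\to A\otimes T(n)\otimes K(R)
\end{equation}
is zero on homotopy groups for every $\bE_1$-ring $R$. By \eqref{eq:cover} and the equivalence $\tau_{\geq0}A\otimes T(n)\simeq A\otimes T(n)$, we may assume that $A$ and $R$ are connective.

The spectrum $K(J_A^{\otimes2}\otimes[R])$ is the total fiber of $K$ applied to the square of connective rings $(\bS\to A)\otimes(\bS\to A)\otimes R$. Let $I:=\fib(\bS\to\THH(A))$, formed in cyclotomic spectra, and put
\[
Y_j:=A\otimes I^{\otimes j}\otimes\THH(R).
\]
Here the first factor $A$ is regarded only as a spectrum. By (T1), (T2) and \eqref{eq:assembly}, the map \eqref{eq:goal} is obtained from
\[
V\otimes\TC(Y_2)\to V\otimes\TC(Y_1)\to V\otimes\TC(Y_0)
\]
by inverting $v$. Inverting $v$ is a filtered colimit. By Lemma \ref{lem:square}, it therefore suffices to show that $Y_2\to Y_1$ and $Y_1\to Y_0$ are null in $\Sp^{BS^1}$.

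Each of these maps is the tensor product of $A\otimes I\to A$ with an object of $\Sp^{BS^1}$. As $A$ is an $\bE_\infty$-ring, $\THH(A)\simeq A^{\otimes S^1}$, and collapsing the circle gives an $S^1$-equivariant ring map $\THH(A)\to A$ \cite[Proposition IV.2.2]{NS18}. The equivariant composite
\[
A\to A\otimes\THH(A)\to A\otimes A\to A
\]
is the identity. Hence the map $A\otimes I\to A$ from the fiber of the first arrow is null in $\Sp^{BS^1}$.
\end{proof}

\subsection{Universal \'etale covers}\label{sec:2.2}

Let $A$ be an $\bE_\infty$-ring with $\Spec\pi_0A$ connected, and let $\Pi$ be the \'etale fundamental group of this scheme at some geometric point. By \cite[Theorem 7.5.0.6]{HA}, a finite continuous $\Pi$-set $S$ determines a finite \'etale $\bE_\infty$-$A$-algebra $A(S)$. We extend this functor to profinite $\Pi$-sets by filtered colimits, and call $\widetilde A:=A(\Pi)$ the \emph{universal cover} of $A$. It is faithfully flat over $A$, with \v Cech nerve $A(\Pi^{\bullet+1})$.

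\begin{proposition}[cf.\ \cite{CM21}]\label{prop:etale}
Suppose in addition that $\pi_0A$ is henselian along an ideal $\mathfrak a$ containing $p$. For every invariant $F$, the invariant $T(n)\otimes F([A]\otimes-)$ is $\widetilde A$-nilpotent of exponent at most $2$.
\end{proposition}
\begin{proof}
As before, we may take $F=K$, test on $X=[R]$, and assume that $A$ and $R$ are connective. Put $\Phi(S):=V\otimes\TC(A(S)\otimes R)$.

We first show that $\Phi(*)\simeq\Tot\Phi(\Pi^{\bullet+1})$, following \cite[\S3]{BMS19}. Consider the augmented cosimplicial object $Y^\bullet:=\THH(A(\Pi^{\bullet+1})\otimes R)$. \'Etale base change \cite{Mat17} gives $\THH(A(S))\simeq A(S)\otimes_A\THH(A)$. So $\pi_tY^\bullet$ is the augmented Amitsur complex of a module along $\pi_0A\to\pi_0\widetilde A$, and it is exact. Thus $Y^\bullet$ and $(Y^\bullet)^{hS^1}$ are limit diagrams. The homotopy orbits of the $t$-th Postnikov layer of $Y^\bullet$ have homotopy groups $\pi_tY^\bullet\otimes H_{*-t}(BS^1)$, which again form exact complexes. So each $(\tau_{\leq t}Y^\bullet)_{hS^1}$ is a limit diagram, and hence so is their inverse limit $(Y^\bullet)_{hS^1}$. The norm sequence gives the same for $(Y^\bullet)^{tS^1}$, and the claim follows from (T2).

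Next, $\Pi$ has $p$-cohomological dimension at most $1$. Indeed, by the henselian hypothesis, $\Pi$ is also the fundamental group of the affine $\bF_p$-scheme $Z=\Spec(\pi_0A/\mathfrak a)$. Let $U\leq\Pi$ be open, with corresponding cover $Z_U$. Then $H^2(U;\bF_p)$ injects into $H^2_{\text{\'et}}(Z_U;\bF_p)$, which is zero by the Artin--Schreier sequence. Passing to the colimit, $H^2(-;\bF_p)$ vanishes on a pro-$p$ Sylow subgroup of $\Pi$. This gives the bound \cite[I.3.3, I.4.1]{Ser97}.

The functor $\Phi$ takes finite disjoint unions to products, and by (T3) it takes cofiltered limits to colimits. Hence $\pi_t\Phi(\Pi^{\bullet+1})$ is the continuous cochain complex of the discrete $p$-power torsion $\Pi$-module $\pi_t\Phi(\Pi)$. The spectral sequence of the totalization therefore has $E_2^{s,t}=0$ for $s\geq2$. It degenerates and converges strongly, so $\pi_*\Phi(*)\to\pi_*\Tot_1\Phi(\Pi^{\bullet+1})$ is injective. After inverting $v$ and applying (T1), we find that
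\[
T(n)\otimes K(A\otimes R)\to\Tot_1\bigl(T(n)\otimes K(A(\Pi^{\bullet+1})\otimes R)\bigr)
\]
is injective on homotopy groups.

Finally, the $A$-algebra map $\widetilde A\otimes A\to\widetilde A$ induces a map of \v Cech nerves $\widetilde A^{\otimes\bullet+1}\otimes A\to A(\Pi^{\bullet+1})$. So the displayed map factors through $\Tot_1(T(n)\otimes K(\widetilde A^{\otimes\bullet+1}\otimes A\otimes R))$. The map to this spectrum is then also injective on homotopy groups. By \eqref{eq:tot}, this is the assertion.
\end{proof}

\section{Chromatic purity and descent}\label{sec:3}

We now deduce the theorems of the introduction.

\subsection{Purity and nuclear purity}

\begin{theorem}[Purity with coefficients]\label{thm:coeff}
Let $n\geq2$ and let $A$ be an $\bE_\infty$-ring. Each of the following induces a motivic $A\otimes T(n)$-equivalence:
\begin{enumerate}
\item an $A\otimes(T(n)\oplus T(n-1))$-equivalence of $\bE_1$-rings;
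\item a map in $\Prd$ that becomes an equivalence after tensoring with $M_n^{2,f}\Mod(A)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $X$ be the cofiber of the induced map of motives. In both cases, Lemma \ref{lem:motivic}(2) applies to the base change of the given map to $A$. So $T(n)\otimes F([A]\otimes Y\otimes X)\simeq0$ for every invariant $F$ and every motive $Y$. Taking $Y=J_A$ and $Y=\one$, we see that both maps in
\[
T(n)\otimes F(J_A^{\otimes2}\otimes X)\to T(n)\otimes F(J_A\otimes X)\to T(n)\otimes F(X)
\]
are equivalences. After tensoring with $A$, their composite is zero on homotopy groups by Theorem \ref{thm:key}. Hence $A\otimes T(n)\otimes F(X)\simeq0$.
\end{proof}

\begin{remark}
The restriction $n\geq2$ is needed. For a prime $\ell\neq p$, the map $\bF_\ell\to0$ is an $\bS_{(p)}$-equivalence, whereas $K_{T(1)}(\bF_\ell)\not\simeq0$ by Quillen's computation.
\end{remark}

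\begin{theorem}[Morava purity]\label{thm:morava}
Let $n\geq2$. Each of the following induces a motivic $K(n)$-equivalence, and in particular an equivalence on $K^{\cont}_{K(n)}$:
\begin{enumerate}
\item a $K(n)\oplus K(n-1)$-equivalence of $\bE_1$-rings;
\item the functors $\C\to L_n\C\leftarrow M_n^2\C$, for $\C\in\Prd$;
\item the completion functor $\C\to\Nuc_{K(n)\oplus K(n-1)}(\C)$, for $\C\in\Prd$.
\end{enumerate}
\end{theorem}
\begin{proof}
We apply Theorem \ref{thm:coeff} with $A=\MU$. By \eqref{eq:MU}, the motivic $\MU\otimes T(n)$-equivalences are the motivic $K(n)$-equivalences. Statement (1) follows from \eqref{eq:MU} at heights $n$ and $n-1$.

For (2), the equivalences $L_i^f\MU\simeq L_i\MU$ give
\[
\mathcal M:=M_n^{2,f}\Mod(\MU)\simeq\fib\bigl(\Mod(L_n\MU)\to\Mod(L_{n-2}\MU)\bigr).
\]
Thus $\mathcal M\simeq L_n\mathcal M$ and $L_{n-2}\mathcal M\simeq0$. The first property says that $\mathcal M\otimes-$ inverts $\C\to L_n\C$. Since $\mathcal M\otimes-$ preserves the short exact sequence $M_n^2\C\to L_n\C\to L_{n-2}\C$, the second says that it inverts $M_n^2\C\to L_n\C$.

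For (3), completion along a smashing ideal becomes an equivalence after tensoring with that ideal; see \cite[Proposition 5.7]{Efi25} and \cite[\S1.3]{Jin26}. So the completion functor becomes an equivalence after applying $M_n^2$. Now apply (2) to its source and its target.
\end{proof}

Passing to unitalizations, (1) also applies to maps of $H$-unital rings and their categories of $H$-modules. Another consequence is that the failure of the telescope conjecture is invisible to $K(m)$-local $K$-theory.

\begin{corollary}
Let $n\geq0$ and $m\geq1$. For every $\C\in\Prd$, the map $K^{\cont}(L_n^f\C)\to K^{\cont}(L_n\C)$ is a $K(m)$-equivalence.
\end{corollary}
\begin{proof}
The map $L_n^f\bS\to L_n\bS$ is an equivalence after inverting $p$, and a $K(i)$-equivalence for all $i\geq1$. It induces a motivic $K(m)$-equivalence, by Theorem \ref{thm:morava}(1) if $m\geq2$, and by Lemma \ref{lem:motivic}(2) and $\langle T(1)\rangle=\langle K(1)\rangle$ if $m=1$. Evaluate the invariant $K(-\otimes[\C])$ on it.
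\end{proof}

\subsection{Optimality}

\begin{theorem}[Optimality]\label{thm:optimal}
Let $n\geq2$ and let $E$ be a spectrum.
\begin{enumerate}
\item $K_{K(n)}$ inverts all $E$-equivalences of $\bE_1$-rings if and only if $\langle E\rangle\geq\langle K(n)\oplus K(n-1)\rangle$.
\item If $K_{T(n)}$ inverts all $E$-equivalences of $\bE_1$-rings, then $\langle E\rangle\geq\langle T(n)\oplus K(n-1)\rangle$. It does invert them if $\langle E\rangle\geq\langle T(n)\oplus(T(n-1)\otimes L_{T(n)}\bS)\rangle$.
\end{enumerate}
\end{theorem}
\begin{proof}
The sufficiency statements are Theorem \ref{thm:morava}(1) and Theorem \ref{thm:coeff}(1) with $A=L_{T(n)}\bS$. For necessity, let $W$ be $K(n)$ or $T(n)$, and suppose that $W\otimes K$ inverts all $E$-equivalences of $\bE_1$-rings.

By Lemma \ref{lem:motivic}(1), so does $W\otimes\THH$. Every $\bE_\infty$-ring is naturally a retract of its $\THH$, so every $E$-equivalence of $\bE_\infty$-rings is a $W$-equivalence. Applying this to the trivial square-zero extension $\bS\to\bS\oplus N$, with $N$ any $E$-acyclic spectrum, gives $\langle E\rangle\geq\langle W\rangle$.

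Let $V$ be finite $p$-local of type $n-1$, and put $R:=E_{n-1}\otimes\End(V)$, so that $\langle R\rangle=\langle K(n-1)\rangle$. The module $E_{n-1}\otimes V$ is a compact generator of $M_n^{2,f}\Mod(E_{n-1})$ with endomorphism ring $R$. Telescopic purity thus gives $K_{T(n)}(R)\simeq K_{T(n)}(E_{n-1})$. This ring spectrum is nonzero by \cite[Theorem A]{Yua21}, so it is not $K(n)$-acyclic \cite[Lemma 2.3]{LMMT24}. Hence $R\to0$ is not an $E$-equivalence, that is, $E\otimes K(n-1)\not\simeq0$. Since $E\otimes K(n-1)$ is a sum of shifts of $K(n-1)$, we conclude that $\langle E\rangle\geq\langle K(n-1)\rangle$.
\end{proof}

For $n=2$ the two bounds in (2) agree, and telescopic purity is optimal. At larger heights the following remains open.

\begin{question}\label{q}
Let $n\geq3$. Does $K_{T(n)}$ invert all $T(n)\oplus K(n-1)$-equivalences of $\bE_1$-rings?
\end{question}

By Theorem \ref{thm:optimal}(2), a negative answer would imply $\langle T(n-1)\otimes L_{T(n)}\bS\rangle\neq\langle K(n-1)\rangle$.

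\subsection{Lubin--Tate descent}

In this subsection $n\geq1$, and $V$ is a finite $p$-local spectrum of type $n+1$. Thus
\[
V\otimes L_{K(n+1)}(-)\simeq L_{n+1}V\otimes-,\qquad L_{n+1}V\simeq L_{n+1}\bS\otimes T(n+1).
\]
An $L_n$-local spectrum is $T(n+1)$-acyclic, and it is $T(n)$-acyclic if and only if it is $K(n)$-acyclic. So Lemma \ref{lem:motivic}(2) gives:
\begin{equation}\label{eq:Kn}
\text{a $K(n)$-equivalence of $L_n$-local rings induces a motivic $T(n+1)$-equivalence.}
\end{equation}

\begin{proposition}\label{prop:Enil}
For every invariant $F$, the invariant $G:=L_{n+1}V\otimes F([L_n^f\bS]\otimes-)$ is $E_n$-nilpotent.
\end{proposition}
\begin{proof}
Let $P$ be periodic complex bordism, with its $\bE_\infty$-structure as a Thom spectrum. By the Hopkins--Ravenel theorem \cite[Chapter 8]{Rav92}, $L_{n+1}\bS_{(p)}$ lies in the thick tensor ideal of $\Sp$ generated by $E_{n+1}$. Since $E_{n+1}$ is a retract of $P\otimes E_{n+1}$, the spectrum $L_{n+1}V$ lies in the thick tensor ideal generated by $P\otimes T(n+1)$. So $G$ is $P$-nilpotent by Theorem \ref{thm:key} and Lemma \ref{lem:nil}(1),(2). By Lemma \ref{lem:nil}(4), it remains to show that $G':=G([P]\otimes-)$ is $E_n$-nilpotent.

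Put $A:=L_{K(n)}P$. Since $L_n^f\bS\otimes P\simeq L_nP$, \eqref{eq:Kn} identifies $G'$ with $L_{n+1}V\otimes F([A]\otimes-)$. The ring $\pi_0A$ is the completion of $\mathbb L[v_n^{-1}]$ at $I_n=(p,v_1,\dots,v_{n-1})$, where $\mathbb L$ is the Lazard ring. It is henselian along $I_n$, and its spectrum is connected because $\pi_0A/I_n$ is a domain. Proposition \ref{prop:etale}, at height $n+1$, shows that $G'$ is $\widetilde A$-nilpotent.

Put $B:=L_{K(n)}\widetilde A$. By \eqref{eq:Kn}, $G'([\widetilde A]\otimes-)\simeq G'([B]\otimes-)$. By Lemma \ref{lem:nil}(3),(4), it now suffices to construct a map of $\bE_\infty$-rings $E_n\to B$.

The ring $\Lambda:=\pi_0\widetilde A/I_n$ is the universal cover of $\pi_0A/I_n$. So the set of $\Lambda$-points of a nonzero finite \'etale $\Lambda$-algebra is finite and nonempty. It follows that any filtered colimit of such algebras has a $\Lambda$-point. In particular there is a map $\bF_{p^n}\to\Lambda$. The formal group over $\Lambda$ has height exactly $n$. By Lazard's theorem \cite[Lecture 14]{Lur10}, its isomorphisms with the Honda formal group are classified by a filtered colimit of nonzero finite \'etale $\Lambda$-algebras. So such an isomorphism exists over $\Lambda$, and hence over $\pi_0B/I_n$. For a complex periodic $K(n)$-local $\bE_\infty$-ring $B$, a map $\bF_{p^n}\to\pi_0B/I_n$ together with such an isomorphism determines an $\bE_\infty$-map $E_n\to B$ \cite[Theorem 5.0.2]{Lur18}.
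\end{proof}

\begin{lemma}\label{lem:local}
Every $T(n+1)$-local module over $K_{T(n+1)}(E_n)$ is $K(n+1)$-local.
\end{lemma}
\begin{proof}
A module over a $K(n+1)$-local ring spectrum is $L_{n+1}$-local, because $L_{n+1}$ is smashing. If it is also $T(n+1)$-local, then it is $K(n+1)$-local. So it suffices to treat $K_{T(n+1)}(E_n)$ itself.

Let $\overline E_n$ be the Lubin--Tate theory over $\overline\bF_p$. By \cite[Proposition 8.3]{ABM} (see also \cite{BM26}), the Hahn--Wilson form of $\BP\langle n\rangle$ admits an $\bE_3$-map to an $\bE_3$-ring whose underlying $\bE_1$-ring is $\overline E_n$. So the spectrum $K_{T(n+1)}(\overline E_n)$ is a module over $K_{T(n+1)}(\BP\langle n\rangle)$. The latter is $K(n+1)$-local, since $L_{n+1}^fK(\BP\langle n\rangle)\simeq L_{n+1}K(\BP\langle n\rangle)$ by \cite[Theorem A]{AK26}. Hence $K_{T(n+1)}(\overline E_n)$ is $K(n+1)$-local.

The ring $\pi_0E_n$ is complete local. Proposition \ref{prop:etale} and Lemma \ref{lem:nil}(5) therefore give
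\[
K_{T(n+1)}(E_n)\simeq\Tot K_{T(n+1)}(\widetilde E_n^{\otimes\bullet+1}\otimes E_n),
\]
as one checks after tensoring with $V$. Each term is a module over $K_{T(n+1)}(\widetilde E_n)$. Since $L_{K(n)}\widetilde E_n\simeq\overline E_n$, this ring is $K_{T(n+1)}(\overline E_n)$ by \eqref{eq:Kn}. So the totalization is a limit of $K(n+1)$-local spectra.
\end{proof}

\begin{theorem}[Lubin--Tate descent]\label{thm:descent}
Let $\C\in\Prd$ be $L_n^f$-local, and put $\C^\bullet:=\Mod(E_n^{\otimes\bullet+1})\otimes\C$.
\begin{enumerate}
\item For every invariant $F$, the map $L_{K(n+1)}F(\C)\to\Tot L_{K(n+1)}F(\C^\bullet)$ is an equivalence.
\item The map $K^{\cont}_{T(n+1)}(\C)\to\Tot K^{\cont}_{T(n+1)}(\C^\bullet)$ is a $K(n+1)$-localization.
\end{enumerate}
\end{theorem}
\begin{proof}
The functor $V\otimes-$ preserves limits and is conservative on $K(n+1)$-local spectra. Since $[L_n^f\bS]\otimes[\C]\simeq[\C]$, statement (1) follows from Proposition \ref{prop:Enil} and Lemma \ref{lem:nil}(5). Each $\C^k$ is $E_n$-linear, so Lemma \ref{lem:local} gives $K^{\cont}_{T(n+1)}(\C^\bullet)\simeq K^{\cont}_{K(n+1)}(\C^\bullet)$. Thus (2) follows from (1).
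\end{proof}

To express this in terms of $\bG_n$, we use the Devinatz--Hopkins functor $S\mapsto E(S)$ from finite continuous $\bG_n$-sets to $K(n)$-local $\bE_\infty$-rings, with $E(\bG_n/U)=E_n^{hU}$. It is contravariant, and it takes finite disjoint unions to products and finite products to $K(n)$-local tensor products. It satisfies $E(*)\simeq L_{K(n)}\bS$ and $L_{K(n)}\colim_UE(\bG_n/U)\simeq E_n$. See \cite{DH04} and \cite[Theorem 5.4.4]{Rog08}.

Put $\F(S):=K_{K(n+1)}(E(S))$, and extend $\F$ to profinite $\bG_n$-sets by $K(n+1)$-local filtered colimits. By \eqref{eq:Kn}, $\F(\bG_n)\simeq K_{K(n+1)}(E_n)$. The cosimplicial spectrum $\F(\bG_n^{\bullet+1})$ consists of the continuous cochains with values in this spectrum, and we define
\[
K_{K(n+1)}(E_n)^{h\bG_n}:=\Tot\F(\bG_n^{\bullet+1}).
\]

\begin{corollary}[Hyperdescent]\label{cor:hyper}
The presheaf $\F$ is a hypersheaf on finite continuous $\bG_n$-sets, and $K_{K(n+1)}(L_{K(n)}\bS)\simeq K_{K(n+1)}(E_n)^{h\bG_n}$. There is a strongly convergent spectral sequence
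\[
H^s_{\cont}\bigl(\bG_n;\pi_t(V\otimes K_{K(n+1)}(E_n))\bigr)\Longrightarrow\pi_{t-s}\bigl(V\otimes K_{K(n+1)}(L_{K(n)}\bS)\bigr),
\]
with discrete coefficients and with a horizontal vanishing line at a finite page.
\end{corollary}
\begin{proof}
Let $S$ be a finite continuous $\bG_n$-set. The natural maps
\[
E(S)\otimes E_n^{\otimes\bullet+1}\leftarrow\colim_UE(S)\otimes E(\bG_n/U)^{\otimes\bullet+1}\to\colim_UE\bigl(S\times(\bG_n/U)^{\bullet+1}\bigr)
\]
are termwise $K(n)$-equivalences of $L_n$-local rings. By \eqref{eq:Kn} and Theorem \ref{thm:descent}(1) for $\C=\Mod(E(S))$, we obtain
\[
\F(S)\iso\Tot\F(S\times\bG_n^{\bullet+1}).
\]
For fixed $k$, the map $(s,g_0,\dots,g_k)\mapsto(g_0s,g_0,\dots,g_k)$ identifies $\coprod_S\bG_n^{k+1}$ with $S\times\bG_n^{k+1}$, naturally in $S$. So $\F(-\times\bG_n^{k+1})$ is the skyscraper sheaf $S\mapsto\prod_S\F(\bG_n^{k+1})$, which is a hypersheaf. Hence $\F$ is a limit of hypersheaves, and so is a hypersheaf.

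The case $S=*$ is the fixed point formula. The homotopy groups of $V\otimes\F(\bG_n^{\bullet+1})$ form the continuous cochain complexes of the discrete modules $\pi_t(V\otimes\F(\bG_n))$, which gives the spectral sequence. Its vanishing line and strong convergence follow from Proposition \ref{prop:Enil} and Lemma \ref{lem:nil}(5).
\end{proof}

\end{document}
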